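\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,braket,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{proposition-definition}[equation]{Proposition-Definition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
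\newcommand{\Uone}{\mathrm{U}(1)}
\newcommand{\SPT}{\mathsf{SPT}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\ob}{ob}

\begin{document}

\title{Fermionic symmetry protected phases in 2d are classified by supercohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A symmetry protected phase is a class of symmetric states that a local Hamiltonian evolution can disentangle if it is allowed to break the symmetry. We classify these phases for interacting lattice fermions in two dimensions with a finite on-site symmetry $G\times\ZZ_2^f$. They form a finite abelian group with exactly the three layers predicted by supercohomology and spin cobordism. For $G=\ZZ_2$ the group is $\ZZ_8$. We allow superpolynomially decaying tails, and assume neither translation invariance nor a symmetric entangler. The proof cuts every domain wall that does not carry a Majorana chain, using a graded simple algebra inserted between two nested algebras.
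\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two states of a quantum lattice system are in the same phase if a local Hamiltonian evolves one into the other in finite time. If the Hamiltonian must respect a symmetry, then the phase of product states splits into symmetry protected topological (SPT) phases~\cite{CGLW}. To classify them one has to find invariants, and one has to show that there are no others.

For fermions in two dimensions with symmetry $G\times\ZZ_2^f$, where $G$ is finite and $\ZZ_2^f$ is the fermion parity, there is a precise conjecture. A domain wall may carry a Majorana chain, a junction of walls may carry a fermion, and a move of the walls may produce a phase factor. These data live in $H^1(G,\ZZ_2)$, $H^2(G,\ZZ_2)$, and $H^3(G,\Uone)$. The last two layers are the supercohomology of Gu and Wen~\cite{GuWen}, and the first was added in~\cite{CBYG,TF,Ware,BGK,WangGu}. The same three layers make up the Pontryagin dual of the reduced spin bordism group of $BG$~\cite{BM}, which is the prediction of topological field theory~\cite{KTTW,FreedHopkins}. The best known instance is the $\ZZ_8$ classification for $G=\ZZ_2$~\cite{Qi,RyuZhang,GuLevin}.

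On the lattice, the rigorous results that we know of for this problem concern invariants. Ogata~\cite{OgataF} constructed one for two-dimensional fermions, following the spin case~\cite{OgataS,Sopenko}. It takes values in a doubled version of the expected data, and its completeness is not addressed there. Completeness is known for spin chains~\cite{KSY}. For two-dimensional spin systems it is proved in~\cite{BDDC} for those states that are prepared by a circuit commuting with the symmetry.

In this paper, we prove that the conjectured list of fermionic phases is exhaustive and has no repetition (\ref{thm:main}). No assumption is made on the evolution that prepares the state, other than the decay of its interactions.

Our method resembles the proof by Kwan, Long, and Haah~\cite{KLH} that two-dimensional fermionic quantum cellular automata are trivial, which in turn extends~\cite{FH}. They insert a central simple graded algebra between two nested algebras on a line, after adding Majorana ancillas. Applied in the middle of every edge of a one-dimensional complex, this leaves only pieces localized at the vertices. We make a similar cut for a state, with the network of domain walls as the complex. Here the inserted algebra must also be one on which the state is nearly pure. Wall's dichotomy between even and odd graded algebras~\cite{Wall} then becomes an obstruction, which is the first invariant. The parity left at the vertices is the second, and the remaining phase factors are the third. Tails make each step approximate, and a Newton iteration removes the error at the end.

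Several ideas are borrowed. Decorating the walls of a fluctuating $G$-valued field goes back to~\cite{CLV}, and underlies the homotopical picture of Kitaev explained in~\cite{Xiong,GJF}; see also~\cite{Kubota}. Moving a symmetry onto regular-representation ancillas is a common device; see e.g.~\cite{SS}. The dichotomy for split fermionic states is due to~\cite{Matsui,BourneOgata}, and was applied to domain walls in~\cite{OgataF}. Our analysis of the boundary symmetry follows~\cite{ElseNayak,KS}, and the iteration is in the spirit of~\cite{BHM,RWW}.

We do not treat antiunitary symmetries, or nontrivial extensions of $G$ by the fermion parity. For general $G$ we determine the three layers and the doubling map from the first to the second, but not the entire extension.

The paper proceeds as follows. In \S\ref{sec:states} we state the theorem and show that a symmetric state locally close to the vacuum is trivial. In \S\ref{sec:GW} we describe the Gu--Wen states. In \S\ref{sec:walls} we cut domain walls and define the invariants. The central step, \S\ref{sec:normal}, brings any state without Majorana walls to a Gu--Wen state. In \S\ref{sec:class} we realize and distinguish all the phases.

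\subsection{Conventions}

Tensor products are $\ZZ_2$-graded, and all states, gates, and automorphisms are even. Sites are the centers of the unit squares of the plane, and distances are $\ell_\infty$. The set $X^{+r}$ is the $r$-neighborhood of~$X$. Two states are \emph{$\epsilon$-close on $X$} if their restrictions to the algebra of $X$ differ in norm by at most~$\epsilon$. We write $O(r^{-\infty})$ for decay faster than every power, and $\delta$ for the coboundary of group cohomology.

\section{States and evolutions}\label{sec:states}

\begin{definition}
A \emph{system} assigns to each site $x$ a graded Hilbert space $\calH_x$ of uniformly bounded dimension, an even unitary representation $U_x$ of $G$, and a $G$-fixed even unit vector~$\ket 0_x$. It is \emph{neutral} if all $U_x$ are trivial. We write $\calA_X$ for the $C^*$-algebra of a set $X$ of sites, $\calA$ for that of all sites, and $\beta_h$ for the action of $h\in G$. The \emph{vacuum} $\omega_0$ is the product of the vectors~$\ket 0_x$. We put $q_x=\one-\ket0\!\bra0_x$ and $P_X=\prod_{x\in X}(\one-q_x)$.
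\end{definition}

\begin{definition}
An \emph{evolution} is the automorphism generated in unit time by a Hamiltonian $\sum_{x,r}H_{x,r}(t)$, measurable in $t$, whose terms are even, are supported on $\{x\}^{+r}$, and obey $\sup_{x,t}\|H_{x,r}(t)\|=O(r^{-\infty})$. It is \emph{symmetric} if every term is $G$-invariant.
\end{definition}

Evolutions form a group. A finite depth circuit is an evolution, and is a symmetric one if its gates are invariant.

\begin{definition}
An \emph{SPT state} is a $G$-invariant state $\omega=\omega_0\circ\alpha$, where $\alpha$ is an evolution that need not be symmetric. We call $\alpha$ a \emph{frame} of~$\omega$. Two invariant states $\omega,\omega'$, possibly on different systems, are \emph{equivalent} if $\omega\otimes\omega_0$ and $\omega_0\otimes\omega'$ are related by a symmetric evolution, after tensoring both with the vacuum of a further system. A state equivalent to a vacuum is \emph{trivial}. The equivalence classes of SPT states form a commutative monoid $\SPT(G)$ under tensor product.
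\end{definition}

\begin{theorem}\label{thm:main}
For every finite group $G$, the monoid $\SPT(G)$ is a finite abelian group. It has subgroups $\SPT(G)\supseteq F_1\supseteq F_2$ with isomorphisms
\begin{align*}
n_1:\ \SPT(G)/F_1&\xrightarrow{\ \sim\ }H^1(G,\ZZ_2),\\
n_2:\ F_1/F_2&\xrightarrow{\ \sim\ }\{n\in H^2(G,\ZZ_2)\mid(-1)^{n\cup n}\text{ is trivial in }H^4(G,\Uone)\},\\
H^3(G,\Uone)&\xrightarrow{\ \sim\ }F_2 .
\end{align*}
Moreover, $n_2(2x)=n_1(x)\cup n_1(x)$ for all $x\in\SPT(G)$, and $\SPT(\ZZ_2)\cong\ZZ_8$.
\end{theorem}

The theorem also covers chiral states. Call an invariant state $\omega$ \emph{invertible} if $\omega\otimes\bar\omega$ is an SPT state for some state $\bar\omega$ of a neutral system.

\begin{corollary}
The classes of invertible invariant states form the direct sum of $\SPT(G)$ and the group of invertible phases without symmetry.
\end{corollary}

\begin{proof}
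Let $\omega^0$ be $\omega$ with the trivial action of~$G$. Since $\bar\omega\otimes\omega^0$ is trivial, $\omega$ is equivalent to $(\omega\otimes\bar\omega)\otimes\omega^0$. The second summand is recovered by forgetting the symmetry, and then so is the first.
\end{proof}

\subsection{Locality}

Let $E_Y:\calA\to\calA_Y$ be the trace-preserving conditional expectation. The following is the standard consequence of Duhamel's formula and the Lieb--Robinson bound for fermions~\cite{NSY}.

\begin{lemma}\label{lem:LR}
Given a bound on the terms of a Hamiltonian, there is a decreasing function $F(r)=O(r^{-\infty})$ with the following property. If two Hamiltonians obey the bound, and every term in which they differ meets a set $Z$, then their evolutions satisfy
\begin{equation}
\|\tau(a)-\tau'(a)\|\le\|a\|\sum_{x\in X}F(\dist(x,Z))\qquad(a\in\calA_X).
\end{equation}
For $X\subseteq Y$, the same bound with $Z=Y^c$ holds for $\|\tau^{\pm1}(a)-E_Y\tau^{\pm1}(a)\|$.
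\end{lemma}

\begin{lemma}\label{lem:pure}
If $\phi$ is $\epsilon$-close on $Z$ to a pure state $\chi$, then $\|\phi-\chi\otimes\phi|_{Z^c}\|=O(\sqrt\epsilon)$. If $\sum_{x\in Z}\phi(q_x)\le\epsilon$, then $\phi$ is $2\sqrt\epsilon$-close to the vacuum on~$Z$.
\end{lemma}

\begin{proof}
The support projection $e\in\calA_Z^{**}$ of $\chi$ is even, so it commutes with~$\calA_{Z^c}$. It satisfies $eae=\chi(a)e$ on $\calA_Z$, and $\phi(e)\ge1-\epsilon$. Compress $\phi$ by~$e$. For the second claim take $e=P_Z$.
\end{proof}

\begin{lemma}\label{lem:moves}
\begin{enumerate}
\item Partition the plane into blocks of bounded size. If two systems are identified by even $G$-equivariant unitaries on the blocks that preserve the vacuum, then corresponding states are equivalent.
\item Let $D$ be a finite depth circuit such that $\Ad D$ commutes with~$\beta$. Then conjugation by $\Ad D$ preserves symmetric evolutions, and $D\otimes D^{-1}$ is a circuit of invariant gates.
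\end{enumerate}
\end{lemma}

\begin{proof}
For (1), swap the two systems block by block along the identification. For (2), apply $\Ad D$ to the terms of the Hamiltonian, and use $D\otimes D^{-1}=(D\otimes\one)\mathsf S(D^{-1}\otimes\one)\mathsf S$, where $\mathsf S$ is the product of on-site swaps~\cite{ANW}.
\end{proof}

\subsection{States near the vacuum}

It is important that the constant below does not depend on the local dimensions.

\begin{proposition}\label{prop:newton}
There is an absolute constant $\epsilon_*>0$ such that the following is true. Let $\phi=\omega_0\circ\tau$ be $G$-invariant, where $\tau$ is an automorphism. Let $\ell$ be a positive integer, and suppose that for all finite $X$, all $a\in\calA_X$, and all $r\ge\ell/2$,
\[
\|\tau^{\pm1}(a)-E_{X^{+r}}\tau^{\pm1}(a)\|\le|X|f(r)\|a\|,\qquad r^2f(r)\le\epsilon_*,\qquad f(r)=O(r^{-\infty}).
\]
If $\phi(P_B)\ge1-\epsilon_*$ for every block $B$ of a grid of side $\ell$, then $\phi\circ\kappa=\omega_0$ for a symmetric evolution~$\kappa$.
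\end{proposition}

\begin{proof}
(One step) In this paragraph $x,y,z$ denote blocks, ordered lexicographically, and implied constants are absolute. Let $\Omega$ be the GNS vector of~$\phi$, and put $s=\sup_x\|(\one-P_x)\Omega\|$. Let $t$ be such that $\tau^{\pm1}$ maps any contraction on at most $49$ blocks to within $t$ of an operator on those blocks and their neighbors. Put $\epsilon=s+t^{1/4}$, and assume $\epsilon\le1$. Since $\omega_0$ is a product state,
\begin{equation}\label{eq:far}
\|(\one-P_x)(\one-P_y)\Omega\|=O(\epsilon^2)\qquad\text{if }\dist(x,y)\ge3\text{ blocks}.
\end{equation}
Define invariant operators
\[
a_x=(\one-P_x)\prod_{y<x,\ \dist(x,y)\le2}P_y,\qquad b_x=a_x-\phi(a_x).
\]
Let $\Pi_x=\tau^{-1}(P_Y)$, where $Y$ consists of the $7\times7$ blocks around~$x$. Then $\Pi_x\Omega=\Omega$. As $\tau(b_x)$ is supported on $Y$ up to $O(t)$, we have $\Pi_xb_x\Pi_x=O(t)$ and $\|b_x\Pi_x\|^2\le s^2+O(t)$. Truncate $b_x\Pi_x-\Pi_xb_x$ to the $9\times9$ blocks around $x$, and average it over~$G$. The result $K_x$ is even, anti-Hermitian, and invariant. The vectors $\Omega$ and $b_x\Omega$ are $G$-fixed, so
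\[
\|K_x\|=O(\epsilon),\qquad K_x\Omega=b_x\Omega+O(t)=a_x\Omega+O(\epsilon^2).
\]
Apply the gates $e^{-K_x}$ in $81$ layers. Fix $z$, and let $N$ be a box of absolute size around $z$ that contains its light cone well inside. In the new state, the norm of $\one-P_z$ applied to the GNS vector is
\begin{equation}\label{eq:firstorder}
\Big\|(\one-P_z)\Big(\one-\sum_{x\in N}a_x\Big)\Omega\Big\|+O(\epsilon^2).
\end{equation}
Now $\one=P_N+\sum_{x\in N}\tilde a_x$, where $\tilde a_x=(\one-P_x)\prod_{y<x,\,y\in N}P_y$. The projections $a_x$ and $\tilde a_x$ differ by factors $P_y$ for which either $y$ is far from $x$, or $y\notin N$ and then $x$ is far from~$z$. By~\eqref{eq:far} the whole of \eqref{eq:firstorder} is $O(\epsilon^2)$.

(Iteration) Perform the $n$-th step, $n\ge0$, with blocks of side $\ell_n=10^{4n}\ell$. The earlier circuits have total range below $\ell_n/10$, so we may take $t_n=O(\ell_n^2f(\ell_n/2))$. Passing to the larger blocks costs an absolute factor, and hence
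\[
\epsilon_{n+1}\le C\epsilon_n^2+t_{n+1}^{1/4}.
\]
If $\epsilon_*$ is small, then $C\epsilon_n\le\frac12$ for all $n$, and $\epsilon_n\to0$. Then $C\epsilon_n$ is eventually below any given power of $10^{-4}$, which gives $\epsilon_n=O(\ell_n^{-\infty})$. Run the $n$-th circuit during a time interval of length~$2^{-n-1}$. Its Hamiltonian has terms of range $O(\ell_n)$ and norm $O(2^n\epsilon_n)=O(\ell_n^{-\infty})$. Thus, all the steps together form a symmetric evolution, after which every $q_x$ has expectation zero.
\end{proof}

\section{Gu--Wen states}\label{sec:GW}

Tile the plane by blocks of side $L$, with a corner at the origin. The blocks are the vertices $v$ of a square complex. Its edges $e$ are the walls between adjacent blocks, and its faces $j$ are the junctions of four blocks. A \emph{configuration} $g$ assigns a label $g_v\in G$ to each vertex, and $G$ acts on configurations by left multiplication. A \emph{flip} at $v$ is a pair $(g',g)$ of configurations that agree away from~$v$. A function of flips is \emph{local} if it depends only on the labels in the $3\times3$ neighborhood $N(v)$.

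\subsection{Cochains}

Let $A$ be an abelian group. Define $C^n(A)=\prod_\sigma\Fun(G^\sigma,A)$, where $\sigma$ ranges over the $n$-cells and $G^\sigma$ is the set of labelings of the vertices of~$\sigma$. Let $d$ be the cellular coboundary. Let $\calP(A)$ be the group of functions $c(g',g)\in A$ of configurations differing at finitely many vertices, which are local on flips and satisfy $c(g'',g')c(g',g)=c(g'',g)$. A cochain $\theta\in C^2(A)$ defines the element $\prod_j\theta_j(g')/\theta_j(g)$ of~$\calP(A)$.

\begin{lemma}\label{lem:round}
Let $\tilde c$ be a local $\Uone$-valued function of flips whose product along every closed path of at most $20$ flips is within $\epsilon$ of~$1$. Then some $c\in\calP(\Uone)$ is within $O(\epsilon)$ of $\tilde c$ on all flips.
\end{lemma}

\begin{proof}
For a finite set $S$ of vertices, let $g^S$ equal $g$ on $S$ and $1$ elsewhere. Let $a(g^S)$ be the product of $\tilde c$ along the lexicographic path from $1$ to~$g^S$. Define the M\"obius components
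\begin{equation}\label{eq:mobius}
\vartheta_S(g)=\prod_{S'\subseteq S}a(g^{S'})^{(-1)^{|S\setminus S'|}}.
\end{equation}
For a flip at $v$, the value $\tilde c(g',g)$ is $\prod_{v\in S\subseteq N(v)}\vartheta_S(g')/\vartheta_S(g)$ up to~$O(\epsilon)$. If $S$ is not contained in a face, then it has two vertices $w,w'$ with $w'\notin N(w)$. A flip at $w$ does not see the label of $w'$, so $\vartheta_S=1+O(\epsilon)$. Define $c$ by keeping the $S$ that are contained in a face.
\end{proof}

\begin{lemma}\label{lem:exact}
The sequence $0\to A\to C^0\to C^1\to C^2\to\calP\to0$ is exact. Its connecting maps give
\[
\frac{(dC^1)^G}{d\big((C^1)^G\big)}\cong H^2(G,A),\qquad
\frac{\calP^G}{\operatorname{im}(C^2)^G}\cong H^3(G,A),\qquad
H^1(G,\calP)\cong H^4(G,A).
\]
The first isomorphism also holds for the complex $C^\bullet_\square$ of a single closed face, compatibly with restriction.
\end{lemma}

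\begin{proof}
By M\"obius inversion as in~\eqref{eq:mobius}, $\Fun(G^\sigma,A)$ is the sum over $S\subseteq\sigma$ of the groups $A_S$ of functions on $G^S$ that are trivial whenever a label is~$1$. The previous proof with $\epsilon=0$ identifies $\calP$ with the product of the $A_S$ over nonempty $S$ contained in a face. For $S=\emptyset$ we find the cochain complex of the plane. Otherwise we find the cells containing $S$, that is, $A_S\to A_S^4\to A_S^4$, or $A_S\to A_S^2$, or $A_S$ alone, ending in degree two. Each has cohomology $A_S$ in degree two only. This proves exactness. The same count shows that $0\to A\to C^0_\square\to C^1_\square\to C^2_\square$ is exact. Finally, $G$ acts freely on $G^\sigma$, so all these cochain groups are coinduced and have no cohomology in positive degree.
\end{proof}

\subsection{Fermions at junctions}

Put a \emph{field} $\CC[G]$ on each vertex, with the left regular representation and the uniform superposition $\ket+$ as its vacuum. The operators $X_v(h):\ket{g_v}\mapsto\ket{g_vh}$ are invariant. Put a neutral fermion mode on each face, and let $\gamma_j$ be one of its two Majorana operators.

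\begin{definition}
For $p\in(dC^1(\ZZ_2))^G$, let $\calT(p)$ be the set of functions
\[
T(g',g)=(\text{a phase})\prod_{j:\,p_j(g')\ne p_j(g)}\gamma_j
\]
that are local on flips and satisfy $T(g'',g')T(g',g)=T(g'',g)$.
\end{definition}

To construct one, write $p=d\lambda$, where $\lambda$ need not be invariant. For an edge $e$ with adjacent faces $j,j'$ put $S_e=\ii\gamma_j\gamma_{j'}$. For $\theta\in C^2(\Uone)$, consider the circuit
\begin{equation}\label{eq:D}
D=\sum_g\ket g\!\bra g\otimes V_g,\qquad V_g=\prod_j\theta_j(g)\prod_eS_e^{\lambda_e(g)},
\end{equation}
with the edges ordered in four layers. Then $T(g',g)=V_{g'}V_g^{-1}$ belongs to~$\calT(p)$. The ratio of two elements of $\calT(p)$ lies in $\calP(\Uone)$, so by~\ref{lem:exact} every $T$ arises from such a circuit~$D=D_T$.

\begin{definition}
The \emph{obstruction} $\ob(p)\in H^1(G,\calP(\Uone))\cong H^4(G,\Uone)$ is the class of $h\mapsto(hT)/T$. It vanishes if and only if some $T\in\calT(p)$ is invariant. For an invariant $T$, the \emph{Gu--Wen state} $\Phi_T$ is the state prepared from the vacuum by~$D_T$.
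\end{definition}

Conjugation by $D_T$ fixes the labels and the second Majorana operators. It maps $\gamma_j$ to $(-1)^{p_j(g)}\gamma_j$, and it maps $X_v(h)$ to
\begin{equation}\label{eq:dressed}
\sum_g\ket{g'}\!\bra g\otimes T(g',g),\qquad g'_v=g_vh .
\end{equation}
So $\Ad D_T$ commutes with $\beta$ if $T$ is invariant, and $\Phi_T$ is an SPT state. For $p=0$ we obtain states $\Phi_c$ with $c\in\calP(\Uone)^G$.

\begin{lemma}\label{lem:GWmoves}
The obstruction depends only on $[p]\in H^2(G,\ZZ_2)$. If $[p]=0$, then $\Phi_T$ is equivalent to some~$\Phi_c$. For each $L$, the assignment $c\mapsto\Phi_c$ induces a homomorphism $\iota_L:H^3(G,\Uone)\to\SPT(G)$.
\end{lemma}

\begin{proof}
If $\lambda'$ is invariant, then composing $D$ with the invariant gates $S_e^{\lambda'_e(g)}$ gives an equivariant bijection $\calT(p)\to\calT(p+d\lambda')$. This proves the first two claims. Likewise, an invariant $\theta$ is a circuit of invariant gates, so $\iota_L$ is well defined. By~\ref{lem:moves}(2), $\Phi_c\otimes\Phi_{c'}$ is equivalent to $\Phi_{cc'}\otimes\omega_0$.
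\end{proof}

\section{Domain walls}\label{sec:walls}

In this section, a configuration assigns a label to every site, and its walls are the unit segments separating different labels.

\begin{definition}
Evolutions $\tau_g$ indexed by configurations form a \emph{local family} if their Hamiltonians obey a common bound and $H_{x,r}$ depends only on the labels in $\{x\}^{+r}$. The family is \emph{covariant} if the terms are unchanged under $g\mapsto hg$ for all $h\in G$. States $\phi_g=\omega_0\circ\tau_g$ form a \emph{wall family} if $\tau_g$ is a local family, $\phi_{hg}=\phi_g$, and $\phi_1=\omega_0$.
\end{definition}

\begin{example}
For an SPT state $\omega$ with a frame $\alpha$, put $\beta_g=\bigotimes_x\Ad U_x(g_x)$. Then
\begin{equation}\label{eq:family}
\phi_g=\omega\circ\beta_g\circ\alpha^{-1}
\end{equation}
is a wall family, which we call that of $(\omega,\alpha)$.
\end{example}

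If $g'=hg$ on a set $Y$, then~\ref{lem:LR} gives, for any wall family,
\begin{equation}\label{eq:agree}
\|(\phi_g-\phi_{g'})|_X\|\le\sum_{x\in X}F(\dist(x,Y^c)).
\end{equation}
In particular, $\phi_g(q_x)$ decays superpolynomially in the distance from $x$ to the walls of~$g$.

\subsection{Even and odd walls}

A graded von Neumann algebra is \emph{even} if it is $\calB(\calK)$ for a graded Hilbert space~$\calK$. It is \emph{odd} if it is $\calB(\calK)\otimes(\CC\one\oplus\CC\gamma)$ with $\calK$ ungraded and $\gamma$ a Majorana operator. We say that these have \emph{type} $0$ and~$1$. As in finite dimensions~\cite{Wall,KLH}, types add modulo $2$ under tensor product.

Fix a point with integer coordinates as the origin. Let $\Gamma$ be the union of the two axes, and $\Lambda_r=[-r,r]^2$. The diagonals divide the sites into four \emph{sectors} $X_i$, $i\in\{\mathrm E,\mathrm N,\mathrm W,\mathrm S\}$, with the sites on the diagonals given to $\mathrm N$ and~$\mathrm S$.

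\begin{lemma}\label{lem:split}
Let $\phi=\omega_0\circ\tau$ for an evolution $\tau$, and suppose $\phi(q_x)\le F(\dist(x,\Gamma))$.
\begin{enumerate}
\item On $\Lambda_r^c$, the state $\phi$ is $\epsilon(r)$-close to $\bigotimes_i\phi|_{X_i}$, where $\epsilon(r)\to0$ at a rate depending only on~$F$.
\item In the GNS representation of $\phi$ we have $\calB(\calH)=\bigotimes_i\calM_i$, where $\calM_i$ is the weak closure of~$\calA_{X_i}$. Each $\calM_i$ is even or odd, and the types sum to zero.
\end{enumerate}
\end{lemma}

Part (2) is the fermionic split property of~\cite{Matsui,BourneOgata,OgataF}.

\begin{proof}
(1) Let $Y$ be the set of $x\notin\Lambda_r$ with $\dist(x,\Gamma)\le|x|/2$. Delete from the Hamiltonian every term that is not supported in one sector. This produces a product state over the sectors, and by~\ref{lem:LR} changes the state on $Y$ by at most $\sum_{x\in Y}F(|x|/5)$ for large~$r$. The other sites outside $\Lambda_r$ have $\phi(q_x)\le F(|x|/2)$, and~\ref{lem:pure} applies to them.

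(2) Put $\psi=\bigotimes_i\phi|_{X_i}$, and let $z\in\calA^{**}$ be the central support of~$\phi$. Since $z$ is even and commutes with $\calA_{\Lambda_r}$, it lies in $\calA_{\Lambda_r^c}^{**}$. So $\psi(z)\ge1-\epsilon(r)$ for every $r$, and $\psi$ is normal in the irreducible representation of~$\phi$. Hence the GNS algebra $\bigotimes_i\calM_i$ of $\psi$ is~$\calB(\calH)$. A slice map is a normal conditional expectation from $\calB(\calH)$ onto $\calM_i$, so $\calM_i$ is a type~I von Neumann algebra~\cite{Tomiyama}. Its even central elements are central in $\calB(\calH)$, and are thus scalars. Therefore its center is $\CC\one$ or $\CC\one\oplus\CC\gamma$, which are the even and the odd case.
\end{proof}

The same argument with central supports shows that the type is determined at infinity. Namely, two such states that are $1$-close on $X_i\setminus\Lambda_r$ for some $r$ have quasi-equivalent restrictions to~$X_i$. Moving the origin changes a sector by a set on which $\sum\phi(q_x)<\infty$, and so does not change its type.

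\begin{proposition-definition}\label{def:n1}
For a wall family there is a homomorphism $n_1:G\to\ZZ_2$ such that any horizontal or vertical half-infinite wall between labels $a$ and $b$ has type $n_1(a^{-1}b)$.
\end{proposition-definition}

\begin{proof}
Let $m_R(a,b)$ be the type of the sector containing a ray $R$ with $a$ on its right and $b$ on its left. By~\eqref{eq:agree} it does not depend on the rest of the configuration, and $m_R(ha,hb)=m_R(a,b)$. A sector without a wall at infinity is even. Joining two rays of different directions into one wall, we get $m_R(a,b)=m_{R'}(b,a)$ from~\ref{lem:split}. Using a third direction, we see that $m=m_R$ is independent of $R$ and symmetric. Three rays give $m(a,b)+m(b,c)=m(a,c)$. Put $n_1(h)=m(1,h)$.
\end{proof}

\subsection{A simple algebra across an even wall}

\begin{proposition}\label{prop:cut}
Let $\phi=\phi_g$, where $g$ consists of two half planes separated by an even wall through the origin. Let $X_\pm$ be the two sectors containing the wall. There exist finite-dimensional graded ancillas $\calK_\pm$ and an even unitary $u$ on $\Lambda_r$ and $\calK_\pm$ that maps $\phi\otimes\omega_0$ to within $\epsilon'(r)$ of
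\[
\zeta_-\otimes\zeta_+\otimes(\text{the vacuum on everything else}).
\]
Here $\zeta_\pm$ is a pure state on $X_\pm\setminus\Lambda_r$ and~$\calK_\pm$. The error $\epsilon'(r)$ tends to zero at a rate depending only on~$F$, and $\dim\calK_\pm=2\dim\calH_{\Lambda_r}$.
\end{proposition}

So, the central simple algebra $u^\dagger\big(\calA_{X_+\setminus\Lambda_r}\otimes\calB(\calK_+)\big)u$ lies between the algebra of $X_+\setminus\Lambda_r$ and the stabilized algebra of $X_+\cup\Lambda_r$, and the state is nearly pure on it. This resembles the simple-between-semisimple lemma of~\cite{KLH}.

\begin{proof}
All four sectors are even, so the GNS space is a tensor product of graded Hilbert spaces for $\Lambda_r$ and the four sets $X_i\setminus\Lambda_r$. Let $\rho_\pm$ be the density matrices of $X_\pm\setminus\Lambda_r$. By~\ref{lem:split}(1) and~\ref{lem:pure}, the density matrix of $\Lambda_r^c$ is $o(1)$-close to $\rho_-\otimes\rho_+\otimes\omega_0$ as $r\to\infty$. Its rank is at most $k=\dim\calH_{\Lambda_r}$. Hence the $k$ largest eigenvalues of $\rho_\pm$ sum to $1-o(1)$.

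Give $\calK_\pm$ dimension $k$ in each parity. We can purify the normalized rank $k$ truncation of $\rho_\pm$ by a homogeneous vector $\zeta_\pm$ of either parity. Choose the parities so that the target vector is even. The initial and the target vectors have $o(1)$-close marginals on~$\Lambda_r^c$. By Uhlmann's theorem, a unitary $u$ on $\Lambda_r$ and the ancillas brings their overlap to $1-o(1)$. This $u$ comes from the polar decomposition of a partial trace of their outer product. The outer product is even, so $u$ can be chosen even.
\end{proof}

\subsection{Parity of a junction}

Two unitarily equivalent pure states are represented by homogeneous vectors in one graded Hilbert space, and so have a \emph{relative parity}. This is additive under tensor product. It is zero if the states are related by an even unitary of $\calA$, or are at distance less than~$2$.

Suppose $n_1=0$, and let $g\in G^4$ be a configuration that is constant on each quadrant. For each half axis $i$ and each pair of labels beside it, choose a homogeneous unit vector of the Hilbert space of the even algebra~$\calM_i$. It defines a pure state $\zeta_i$ on~$X_i$. Make the choice invariant under left multiplication of the pair. By~\ref{lem:split}(2), the state $\bigotimes_i\zeta_i$ is unitarily equivalent to~$\phi_g$. Let $p_\square(g)$ be their relative parity. A different choice of the $\zeta_i$ adds to $p_\square$ four invariant functions of adjacent pairs of labels.

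\begin{definition}\label{def:n2}
The class of $p_\square$ in $(C^2_\square(\ZZ_2))^G/d\big((C^1_\square(\ZZ_2))^G\big)$ is denoted by~$n_2$.
\end{definition}

This quotient contains $H^2(G,\ZZ_2)$ by~\ref{lem:exact}, and we will see in~\ref{prop:normal} that $n_2(\omega,\alpha)$ lies in that subgroup. Both $n_1$ and $n_2$ are additive under tensor product of wall families.

\begin{lemma}\label{lem:double}
For any wall family, $n_2(\phi\otimes\phi)=n_1(\phi)\cup n_1(\phi)$.
\end{lemma}

\begin{proof}
In an even sector use $\zeta\otimes\zeta$ for any homogeneous~$\zeta$. In an odd sector use any pure states on the even parts of the two copies of $\calM_i$, together with $\ii\gamma_i\gamma_i'=1$ for their central Majorana operators. If $2k$ sectors are odd, then the parity operator of one copy is $\pm\ii^k\gamma_1\cdots\gamma_{2k}$ times those of the even sectors. Since
\[
(\ii^k\gamma_1\cdots\gamma_{2k})(\ii^k\gamma'_1\cdots\gamma'_{2k})=(-1)^k\prod_i(\ii\gamma_i\gamma_i'),
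\]
we get $p_\square=k\bmod2$. Let $m$ be the edge cochain of types, which represents $n_1$, lifted to $\{0,1\}\subset\ZZ$. Up to invariant edge terms, $k=\frac12dm$. This is the Bockstein of $n_1$, which equals $n_1\cup n_1$.
\end{proof}

\begin{lemma}\label{lem:covariant}
Let $\kappa_g$ be a covariant family of evolutions, and let $\eta_g$ be $\kappa_1^{-1}\circ\kappa_g$ or $\kappa_g\circ\kappa_1^{-1}$. Then the wall families $\phi_g$ and $\phi_g\circ\eta_g$ have the same $n_1$, and the same $n_2$ if $n_1=0$.
\end{lemma}

\begin{proof}
In the interaction picture, $\eta_g$ is generated by $\sum_{x,r}\tau_t(H^g_{x,r}-H^1_{x,r})$, where the evolutions $\tau_t$ do not depend on~$g$. By covariance, a term vanishes unless $\{x\}^{+r}$ meets a wall. Let $g$ be constant on quadrants, and let $g^i$ be the configuration of two half planes that extends its wall in~$X_i$. For $x\in X_i$, replace $H^g_{x,r}$ by $H^{g^i}_{x,r}$ and apply $E_{X_i}$ to the term. These changes are summable in norm. Indeed, the terms with $r\ge|x|/5$ are summable by themselves. The other nonzero terms lie deep inside a sector, where $g=g^i$ and~\ref{lem:LR} applies.

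Therefore, $\eta_g$ is $\bigotimes_i\eta_i$ composed with conjugation by an even unitary of~$\calA$. Here $\eta_i$ is an automorphism of $\calA_{X_i}$ that depends only on the two labels, up to left multiplication. So the types are unchanged, and the states $\zeta_i\circ\eta_i$ give the same~$p_\square$.
\end{proof}

\begin{corollary}\label{cor:trivialzero}
If $\omega$ is trivial, then $n_1(\omega,\alpha)=0$ and $n_2(\omega,\alpha)=0$ for every frame~$\alpha$.
\end{corollary}

\begin{proof}
After tensoring with a vacuum, $\omega=\omega_0\circ\tau$ for a symmetric~$\tau$. The family $\kappa_g=\beta_g^{-1}\tau\beta_g\alpha^{-1}$ is covariant, because $\beta_g^{-1}\tau\beta_g$ is generated by the terms $\beta_g^{-1}(H_{x,r})$. Since $\omega_0\circ\beta_g=\omega_0=\omega_0\circ\kappa_1$, we have $\phi_g=\omega_0\circ\kappa_1^{-1}\circ\kappa_g$. Apply~\ref{lem:covariant} to the constant family~$\omega_0$.
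\end{proof}

\section{Normal form}\label{sec:normal}

This section is devoted to the following.

\begin{proposition}\label{prop:normal}
Let $\omega$ be an SPT state with a frame $\alpha$ such that $n_1(\omega,\alpha)=0$. For every sufficiently large $L\in10\ZZ$, the state $\omega$ is equivalent to a Gu--Wen state $\Phi_T$ with blocks of side $L$, where $T\in\calT(p)$ and $[p]=n_2(\omega,\alpha)$.
\end{proposition}

Below, configurations are constant on blocks, and $o(1)$ refers to $L\to\infty$, uniformly in the position and the configuration.

Add a field in the state $\ket+$ at the center of each block. Let $U_v$ be the representation on the original sites of block $v$, which we call \emph{matter}. The block unitary $\sum_{h}\ket h\!\bra h\otimes U_v(h)^{-1}$ preserves the vacuum, and carries the symmetry to one that acts on the field alone. By~\ref{lem:moves}(1) we may pass to this system. The matter is now neutral, so $\alpha^{-1}$ is a symmetric evolution, and we apply it. In the resulting state the labels are independent and uniform. Given the labels $g$, the matter is in the state $\phi_g$ of~\eqref{eq:family}.

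For every edge $e$ and every pair of labels, extend the wall to a full line, and apply~\ref{prop:cut} at the midpoint of the wall with $r=L/10$. We choose the unitary to be invariant under left multiplication of the pair. Controlled by the two labels, it is then an invariant gate. We apply all these \emph{edge gates}, with neutral ancillas. For a junction $j$, let $Q_j$ consist of the matter in the square of side $L$ centered at $j$, the four ancillas $\calK_\pm$ that face $j$, and one new neutral fermion mode. The $Q_j$ partition everything except the field.

\begin{lemma}\label{lem:junction}
After the edge gates, $\phi_g$ is $o(1)$-close on $Q_j$ to a pure state $\chi_j(g)$. This state depends only on the four labels at $j$, and $\chi_j(hg)=\chi_j(g)$. Its parity $p_j(g)$ represents $n_2(\omega,\alpha)$ when $j$ is the origin.
\end{lemma}

\begin{proof}
Only four edge gates meet $Q_j$, and they are supported within distance $0.6L$ of~$j$. By~\eqref{eq:agree} we may replace $g$ by the configuration that extends the four labels to four quadrants.

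Consider one of the four walls, with the box $\Lambda_r$ at its midpoint and the sector $X_+$ that points away from~$j$. On $X_+\cup\Lambda_r$ our state is $o(1)$-close to that of the full line, again by~\eqref{eq:agree}. So after the gate it is $o(1)$-close to $\zeta_+\otimes\omega_0$ on $X_+\setminus\Lambda_r$, $\calK_+$, and~$\Lambda_r$. The four outward sectors are disjoint from each other and from~$Q_j$. A site outside $Q_j$, the boxes, and these sectors is at distance at least $\dist(x,j)/6$ from the walls, so the sum of $\phi_g(q_x)$ over such sites is~$o(1)$. By~\ref{lem:pure}, the state outside $Q_j$ is $o(1)$-close to the product of the four $\zeta_+$ and a vacuum. The total state is pure, and hence its density matrix on $Q_j$ has an eigenvalue $1-o(1)$. Let $\chi_j$ be the eigenvector, which is homogeneous.

For the last claim, use in~\ref{def:n2} the states $\zeta_+$ extended by the vacuum. The gates are even, so the relative parity is that of~$\chi_j$.
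\end{proof}

Next we apply invariant \emph{junction gates}. Controlled by the four labels, each is an even unitary on $Q_j$ that sends $\chi_j(g)$ to $\gamma_j^{p_j(g)}\ket0$. Let $u_g$ be the circuit of all edge and junction gates for the labels~$g$. Let $\phi'_g$ be the conditional state after $u_g$, and let $\Psi$ be the total state. It is equivalent to~$\omega$.

For configurations differing at finitely many vertices, define even unitaries
\[
O(g',g)=u_{g'}\,\alpha\Big(\prod_vU_v(g_v'^{-1}g_v)\Big)\,u_g^{-1},
\]
in which all but finitely many gates act by conjugation. They are invariant under left multiplication, satisfy $O(g'',g')O(g',g)=O(g'',g)$, and carry $\phi'_g$ to~$\phi'_{g'}$. The operator $X_v(h)$ fixed the initial state. Following it through our transformations, we see that
\begin{equation}\label{eq:stab}
\sum_g\ket{g'}\!\bra g\otimes O(g',g),\qquad g'_v=g_vh,
\end{equation}
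has expectation $1$ in~$\Psi$.

\begin{lemma}\label{lem:flips}
For large $L$ we have $p\in(dC^1(\ZZ_2))^G$, and there is an invariant $T\in\calT(p)$ such that $\phi'_g\big(|O(g',g)-T(g',g)|^2\big)=o(1)$ on all flips.
\end{lemma}

\begin{proof}
Consider a flip at $v$, and let $Q$ be the union of the $Q_j$ over the four corners of the block. Truncate the factor $\alpha(U_v(\cdot))$ to the $L/10$-neighborhood of the block. This replaces $O$ by an even operator $\tilde O$ on $Q$ with $\|O-\tilde O\|=o(1)$, and $\tilde O$ is a local invariant function of the flip. On $Q$, the state $\phi'_g$ is $o(1)$-close to the Fock vector $\ket{p(g)}$, and likewise for~$g'$. Hence $|\braket{p(g')|\tilde O|p(g)}|=1-o(1)$. Since $\tilde O$ is even, the flip preserves $\sum_jp_j$. That is, $p$ maps to zero in $\calP(\ZZ_2)$, and $p\in dC^1$ by~\ref{lem:exact}.

Let $\tilde T(g',g)$ be the product of the $\gamma_j$ with $p_j(g')\ne p_j(g)$, with the phase that makes $\braket{p(g)|\tilde T^\dagger\tilde O|p(g)}$ positive. It is local and invariant, and $\phi'_g(|O-\tilde T|^2)=o(1)$. Along a closed path of at most $20$ flips, the product of the $O$ is $\one$ and the product of the $\tilde T$ is a scalar, which must then be $1+o(1)$. Divide $\tilde T$ by any element of $\calT(p)$ and apply~\ref{lem:round}. We obtain $T_1\in\calT(p)$ that is $o(1)$-close to $\tilde T$ on flips.

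It remains to restore the invariance. The ratio $(hT_1)/T_1$ is $1+o(1)$ on flips. Its principal logarithm defines an element $b_h\in\calP(\ii\mathbb R)$, because the relations among flips are generated by closed paths of length at most four. We have $b_{hk}=b_h+hb_k$. Therefore, $T=T_1\exp\big(|G|^{-1}\sum_hb_h\big)$ is invariant.
\end{proof}

\begin{proof}[Proof of~\ref{prop:normal}]
The state $\Psi'=\Psi\circ\Ad D_T$ is $G$-invariant. Comparing \eqref{eq:dressed} with~\eqref{eq:stab}, we get $\Psi'(X_v(h))=1-o(1)$ from~\ref{lem:flips}. Thus each field is in its vacuum with probability $1-o(1)$. By~\ref{lem:junction} the same holds for each~$Q_j$.

The state $\Psi'$ is obtained from the vacuum by $\alpha$, $\alpha^{-1}$, and circuits of total range at most $cL$, where $c$ is an absolute integer. Take $\ell=100cL$. For $r\ge\ell/2$, the tail $f(r)$ of this automorphism is at most $F(r/4)$ times a polynomial in $r$ that does not depend on~$L$. A block of side $\ell$ meets a bounded number of fields and sets~$Q_j$. So the hypotheses of~\ref{prop:newton} hold for large $L$, and $\Psi'\circ\kappa=\omega_0$ for a symmetric evolution~$\kappa$. By~\ref{lem:moves}(2), the conjugate of $\kappa$ by $\Ad D_T$ is a symmetric evolution, and it takes $\Psi$ to~$\Phi_T$. Finally, $[p]=n_2(\omega,\alpha)$ by~\ref{lem:junction} and the last claim of~\ref{lem:exact}.
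\end{proof}

\begin{corollary}\label{cor:group}
The monoid $\SPT(G)$ is a group. The invariant $n_1$ is a homomorphism on it, and $n_2$ is a homomorphism on $F_1=\ker n_1$ with $\ob\circ\,n_2=0$. The group $F_2=\ker n_2$ has at most $|H^3(G,\Uone)|$ elements.
\end{corollary}

\begin{proof}
With product frames, $\omega^{\otimes2}$ has $n_1=0$ and $\omega^{\otimes4}$ has $n_2=0$. By~\ref{prop:normal} and~\ref{lem:GWmoves}, the class of $\omega^{\otimes4}$ lies in the image of some~$\iota_L$. So $\omega$ has an inverse~$\bar\omega$. If $\omega'$ is equivalent to $\omega$, then $\omega'\otimes\bar\omega$ is trivial. By~\ref{cor:trivialzero} and additivity, the invariants of $\omega'$ in any frame equal those of $\bar\omega$ in a fixed frame. Hence they depend only on the phase. The obstruction vanishes because~\ref{prop:normal} supplies an invariant~$T$. Any finitely many elements of $F_2$ lie in the image of one $\iota_L$, which gives the bound.
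\end{proof}

\section{Classification}\label{sec:class}

\subsection{Realizing the invariants}

A \emph{wall model} consists of pure states $\psi_g$ of a neutral system and even unitaries $T(g',g)$ for the flips of a single site, subject to the following conditions. The states satisfy $\psi_{hg}=\psi_g$ and $\psi_1=\omega_0$. The unitaries are invariant under left multiplication, are supported within a bounded distance of the flip, and carry $\psi_g$ to~$\psi_{g'}$. Both the local expectation values and the unitaries depend only on the labels within a bounded distance. Finally, the product of the unitaries along a closed path has expectation $1$ in the initial state.

Color the sites periodically so that sites of one color are far apart. Let $V(g',g)$ be the finite depth circuit that changes $g$ to $g'$ one color at a time. The circuits $V(g,1)$ make $\psi_g$ a wall family. Put a field on every site, and define circuits
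\[
W_g=\sum_z\ket z\!\bra z\otimes V(gz,g),
\]
where $gz$ is the sitewise product of configurations.

\begin{lemma}\label{lem:model}
The state $\Phi$ prepared by $W_1$ is an SPT state, and its invariants are those of the wall family~$\psi_g$.
\end{lemma}

\begin{proof}
Apply $W_g$ to $\ket+\otimes\psi_g$. The expectation of an operator that changes finitely many labels from $z$ to $z'$, times a local matter operator $a$, is an average over $z$ of
\[
\psi_g\big(V(gz',g)^\dagger\,a\,V(gz,g)\big)=\psi_{gz}\big(V(gz',gz)^\dagger a\big).
\]
To check this equality we may set $z=1$ far away, and then it is the condition on closed paths. So the state obtained is $\Phi\circ\beta_g$. For constant $g$ this shows that $\Phi$ is invariant. The family $W_g$ is covariant, so in the frame given by $W_1$ the claim follows from~\ref{lem:covariant}.
\end{proof}

\begin{example}\label{ex:GW}
Suppose $\ob(p)=0$ and take $L=1$. Adding a constant cochain, we may assume $p(1)=0$. The Fock states $\ket{p(g)}$ with an invariant $T\in\calT(p)$ form a wall model, whose state is~$\Phi_T$. They are product states, so $n_1=0$. Taking Fock states for the $\zeta_i$, we find that $p_\square$ is the occupation of the central junction. So $n_2(\Phi_T)=[p]$. In particular, the image of $\iota_1$ lies in~$F_2$.
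\end{example}

\begin{example}\label{ex:TF}
For $G=\ZZ_2$, a wall model is constructed in~\cite{TF,Ware}. There $\psi_g$ is a product of Majorana dimers, with the pairing shifted by one step along every wall. A Kasteleyn orientation makes the flips even, and the commuting plaquette terms of the Hamiltonian supply the~$T(g',g)$. A sector containing one wall has an odd number of Majorana operators whose partners are outside, so $n_1\ne0$. Let any $G$ act on this model through a homomorphism $\chi:G\to\ZZ_2$. We obtain a state with $n_1=\chi$.
\end{example}

\subsection{The symmetry on a boundary}

For a homogeneous unitary $u$, write $\Ad^f(u)$ for the graded conjugation $a\mapsto(-1)^{|u||a|}uau^\dagger$.

Let $T\in\calT(p)$, not necessarily invariant, be given by the circuit~\eqref{eq:D}. We write out the connecting maps of~\ref{lem:exact}. First, $\delta\lambda=d\xi$, and $\delta\xi=n$ is a constant cocycle representing~$[p]$. Second, let $b^2(h)\in C^2(\Uone)$ represent $(hT)/T$. Then $\delta b^2=db^1$ and $\delta b^1=db^0$, and the constant $\delta b^0$ represents~$\ob(p)$. If $T$ is invariant, we take all $b^i=1$.

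Let $D_+$ consist of the factors of $D$ whose edges and faces have all vertices in the upper half plane. The product of the $S_e$ around a vertex is a scalar. For a vertex $v$ in the lowest row one edge is missing, and the product is instead proportional to $\gamma_{v-}\gamma_{v+}$, where $v\pm$ are the two faces below~$v$. Hence $D_+^\dagger\beta_h(D_+)$ acts by conjugation as $\prod_jb^2_j(h)\cdot B(h)$, with $j$ in the upper half plane, where
\[
B(h)=(\text{local phases})\prod_{v\in\text{row}}(\gamma_{v-}\gamma_{v+})^{\xi_v(h)}
\]
is a circuit along the row. Keep the gates of $B(h)$ in the sector $X_{\mathrm E}$, and compose with~$\beta_h$. This defines an automorphism $\sigma_h$ of~$\calA_{X_{\mathrm E}}$.

The maps $\Ad(D_+^\dagger\beta_h(D_+))\circ\beta_h$ form an action of~$G$. Using this, and the telescoping of $db^1$ and of $\prod_v(\gamma_{v-}\gamma_{v+})^{n(h,k)}$, we obtain
\begin{equation}\label{eq:boundary}
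\sigma_h\sigma_k=\Ad\Big(\prod_{e\in\text{half row}}b^1_e(h,k)^{\pm1}\Big)\circ\Ad^f(u(h,k))\circ\sigma_{hk}.
\end{equation}
Here $u(h,k)$ is $\gamma_0^{n(h,k)}$ times a phase, where $\gamma_0$ sits at the end of the half row. The phase acts trivially on distant flips, so by M\"obius inversion it depends on finitely many labels. Associativity in~\eqref{eq:boundary} gives
\begin{equation}\label{eq:assoc}
u(h,k)\,u(hk,l)=a(h,k,l)\,\sigma_h(u(k,l))\,u(h,kl),
\end{equation}
where $a$ is a scalar times $(b^0)^{\pm1}$ at the end vertex. If $p=0$, $\lambda=0$, and $T=c$ is invariant, then the passage from $\theta$ to $B$, $u$, and $a$ is the connecting map of~\ref{lem:exact}. In that case $a$ represents $[c]^{\pm1}\in H^3(G,\Uone)$.

\begin{lemma}[cf.~\cite{GuWen,ElseNayak}]\label{lem:obstruction}
We have $\ob(p)=[(-1)^{n\cup n}]$, where $n=[p]$.
\end{lemma}

\begin{proof}
Rebracket $u(h,k)u(hk,l)u(hkl,m)$ by~\eqref{eq:assoc} along the two sides of the pentagon. Functions of the labels commute with every~$u$. One side uses~\eqref{eq:boundary} in the form
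\[
u(h,k)\,\sigma_{hk}(u(l,m))=(-1)^{n(h,k)n(l,m)}\,\sigma_h\sigma_k(u(l,m))\,u(h,k).
\]
So $\delta a=(-1)^{n\cup n}$. On the other hand, $\delta a$ is $(\delta b^0)^{\pm1}$ times the coboundary of a scalar cochain.
\end{proof}

\begin{lemma}\label{lem:implement}
Let $\Phi$ be a Gu--Wen state, or a tensor product of two with the product automorphisms~$\sigma_h$. Suppose $\Phi$ is trivial. Then, after tensoring with a vacuum, there is a type~I factor $\calN$ containing the even part of $\calA_{X_{\mathrm E}}$ as a weakly dense subalgebra, on which $\sigma_h=\Ad w_h$ for some unitaries $w_h\in\calN$.
\end{lemma}

\begin{proof}
Write $\Phi=\omega_0\circ\tau$ with $\tau$ symmetric. Let $\tau_+$ be generated by the terms supported in the upper half plane, and put $\phi=\omega_0\circ\tau_+\circ\Ad D_+$. By~\ref{lem:LR}, $\phi(q_x)$ decays superpolynomially away from the horizontal axis, so~\ref{lem:split} applies. The state $\phi$ is invariant under $\Ad B(h)\circ\beta_h$, which is therefore implemented by a unitary in the GNS representation. Up to a local unitary, this automorphism is a product over the four sectors, with $\sigma_h$ as the eastern factor. Thus $\sigma_h$ extends to a graded automorphism of~$\calM_{\mathrm E}$. The even part of $\calM_{\mathrm E}$ is a type~I factor if $\calM_{\mathrm E}$ is odd or trivially graded, and then we take it as~$\calN$.

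Otherwise, $\calM_{\mathrm E}$ is even with a nontrivial grading. In that case, tensor $\phi$ with a neutral Majorana chain along the horizontal axis. This makes $\calM_{\mathrm E}$ odd without affecting the extension of $\sigma_h$, which acts trivially on the new sites. In either case, every automorphism of the type~I factor $\calN$ is inner.
\end{proof}

\begin{proposition}\label{prop:distinct}
\begin{enumerate}
\item The homomorphism $\iota_L$ is injective.
\item If $G=\ZZ_2$ and $[p]\ne0$, then $\Phi_T\otimes\Phi_T$ is nontrivial.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose $\Phi_c$ is trivial. The $u(h,k)$ are even, so \eqref{eq:boundary} and~\ref{lem:implement} give $w_hw_k=\mu(h,k)u(h,k)w_{hk}$ with scalars~$\mu$. Comparing the two bracketings of $w_hw_kw_l$ with~\eqref{eq:assoc}, we find $a=\delta\mu$. Hence $[c]$ is trivial.

(2) Let $s$ be the generator, and normalize the cochains so that $\sigma_1$ is the identity and $n(s,s)=1$. Then $\sigma=\sigma_s$ satisfies $\sigma^2=\Ad^f(u)$ with $u$ odd. The unitary $\sigma(u)$ implements the same automorphism, so $\sigma(u)=zu$ for a scalar~$z$. From $z^2u=\sigma^2(u)=\Ad^f(u)(u)=-u$ we get $z^2=-1$. For two copies, $(\sigma\otimes\sigma)^2$ is conjugation by the even unitary $u\otimes u$, and $\sigma\otimes\sigma$ sends this unitary to its negative. If the state were trivial, then $w_s^2$ would be proportional to $u\otimes u$. But $w_s$ commutes with its own square, which is a contradiction.
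\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group structure and the filtration are given by~\ref{cor:group}. By~\ref{ex:TF}, $n_1$ is onto $H^1(G,\ZZ_2)$. By~\ref{cor:group} and~\ref{ex:GW}, the image of $n_2$ is the set of classes with zero obstruction, and~\ref{lem:obstruction} identifies that set. By~\ref{ex:GW} and~\ref{prop:distinct}(1), $\iota_1$ embeds the finite group $H^3(G,\Uone)$ in~$F_2$. It is onto by the bound in~\ref{cor:group}. The doubling formula is~\ref{lem:double}.

For $G=\ZZ_2$ we have $H^4(G,\Uone)=0$, so each layer is $\ZZ_2$ and the group has order~$8$. Let $x$ have $n_1(x)\ne0$. Then $n_2(2x)=n_1(x)\cup n_1(x)\ne0$, so by~\ref{prop:normal} the phase $2x$ contains a Gu--Wen state with $[p]\ne0$. By~\ref{prop:distinct}(2), $4x\ne0$. Therefore $x$ has order~$8$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CGLW} X.~Chen, Z.-C.~Gu, Z.-X.~Liu, and X.-G.~Wen, \emph{Symmetry protected topological orders and the group cohomology of their symmetry group}, Phys. Rev. B \textbf{87}, 155114 (2013).

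\bibitem{GuWen} Z.-C.~Gu and X.-G.~Wen, \emph{Symmetry-protected topological orders for interacting fermions: Fermionic topological nonlinear $\sigma$ models and a special group supercohomology theory}, Phys. Rev. B \textbf{90}, 115141 (2014).

\bibitem{CBYG} M.~Cheng, Z.~Bi, Y.-Z.~You, and Z.-C.~Gu, \emph{Classification of symmetry-protected phases for interacting fermions in two dimensions}, Phys. Rev. B \textbf{97}, 205109 (2018).

\bibitem{TF} N.~Tarantino and L.~Fidkowski, \emph{Discrete spin structures and commuting projector models for two-dimensional fermionic symmetry-protected topological phases}, Phys. Rev. B \textbf{94}, 115115 (2016).

\bibitem{Ware} B.~Ware, J.~H.~Son, M.~Cheng, R.~V.~Mishmash, J.~Alicea, and B.~Bauer, \emph{Ising anyons in frustration-free Majorana-dimer models}, Phys. Rev. B \textbf{94}, 115127 (2016).

\bibitem{BGK} L.~Bhardwaj, D.~Gaiotto, and A.~Kapustin, \emph{State sum constructions of spin-TFTs and string net constructions of fermionic phases of matter}, JHEP \textbf{04}, 096 (2017).

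\bibitem{WangGu} Q.-R.~Wang and Z.-C.~Gu, \emph{Construction and classification of symmetry-protected topological phases in interacting fermion systems}, Phys. Rev. X \textbf{10}, 031055 (2020).

\bibitem{BM} G.~Brumfiel and J.~Morgan, \emph{The Pontrjagin dual of 3-dimensional spin bordism}, arXiv:1612.02860.

\bibitem{KTTW} A.~Kapustin, R.~Thorngren, A.~Turzillo, and Z.~Wang, \emph{Fermionic symmetry protected topological phases and cobordisms}, JHEP \textbf{12}, 052 (2015).

\bibitem{FreedHopkins} D.~S.~Freed and M.~J.~Hopkins, \emph{Reflection positivity and invertible topological phases}, Geom. Topol. \textbf{25}, 1165 (2021).

\bibitem{Qi} X.-L.~Qi, \emph{A new class of $(2+1)$-dimensional topological superconductors with $\ZZ_8$ topological classification}, New J. Phys. \textbf{15}, 065002 (2013).

\bibitem{RyuZhang} S.~Ryu and S.-C.~Zhang, \emph{Interacting topological phases and modular invariance}, Phys. Rev. B \textbf{85}, 245132 (2012).

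\bibitem{GuLevin} Z.-C.~Gu and M.~Levin, \emph{Effect of interactions on two-dimensional fermionic symmetry-protected topological phases with $Z_2$ symmetry}, Phys. Rev. B \textbf{89}, 201113 (2014).

\bibitem{OgataF} Y.~Ogata, \emph{An invariant of symmetry protected topological phases with on-site finite group symmetry for two-dimensional Fermion systems}, arXiv:2110.04672.

\bibitem{OgataS} Y.~Ogata, \emph{An $H^3(G,\mathbb T)$-valued index of symmetry-protected topological phases with on-site finite group symmetry for two-dimensional quantum spin systems}, Forum Math. Pi \textbf{9}, e13 (2021).

\bibitem{Sopenko} N.~Sopenko, \emph{An index for two-dimensional SPT states}, arXiv:2101.00801.

\bibitem{KSY} A.~Kapustin, N.~Sopenko, and B.~Yang, \emph{A classification of invertible phases of bosonic quantum lattice systems in one dimension}, J. Math. Phys. \textbf{62}, 081901 (2021).

\bibitem{BDDC} A.~Bols, W.~De~Roeck, M.~De~Wilde, and B.~de~O.~Carvalho, \emph{A complete classification of 2d symmetry protected states with symmetric entanglers}, arXiv:2603.09959.

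\bibitem{KLH} J.~Kwan, D.~M.~Long, and J.~Haah, \emph{Fermionic quantum cellular automata in 2d are trivial}, arXiv:2609.09317.

\bibitem{FH} M.~Freedman and M.~B.~Hastings, \emph{Classification of quantum cellular automata}, Commun. Math. Phys. \textbf{376}, 1171 (2020).

\bibitem{Wall} C.~T.~C.~Wall, \emph{Graded Brauer groups}, J. Reine Angew. Math. \textbf{213}, 187 (1964).

\bibitem{CLV} X.~Chen, Y.-M.~Lu, and A.~Vishwanath, \emph{Symmetry-protected topological phases from decorated domain walls}, Nat. Commun. \textbf{5}, 3507 (2014).

\bibitem{Xiong} C.~Z.~Xiong, \emph{Minimalist approach to the classification of symmetry protected topological phases}, J. Phys. A \textbf{51}, 445001 (2018).

\bibitem{GJF} D.~Gaiotto and T.~Johnson-Freyd, \emph{Symmetry protected topological phases and generalized cohomology}, JHEP \textbf{05}, 007 (2019).

\bibitem{Kubota} Y.~Kubota, \emph{Stable homotopy theory of invertible gapped quantum spin systems I: Kitaev's $\Omega$-spectrum}, arXiv:2503.12618.

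\bibitem{SS} S.~Seifnashri and W.~Shirley, \emph{Disentangling anomaly-free symmetries of quantum spin chains}, arXiv:2503.09717.

\bibitem{Matsui} T.~Matsui, \emph{Split property and fermionic string order}, arXiv:2003.13778.

\bibitem{BourneOgata} C.~Bourne and Y.~Ogata, \emph{The classification of symmetry protected topological phases of one-dimensional fermion systems}, Forum Math. Sigma \textbf{9}, e25 (2021).

\bibitem{ElseNayak} D.~V.~Else and C.~Nayak, \emph{Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge}, Phys. Rev. B \textbf{90}, 235137 (2014).

\bibitem{KS} A.~Kapustin and N.~Sopenko, \emph{Anomalous symmetries of quantum spin chains and a generalization of the Lieb--Schultz--Mattis theorem}, arXiv:2401.02533.

\bibitem{BHM} S.~Bravyi, M.~B.~Hastings, and S.~Michalakis, \emph{Topological quantum order: stability under local perturbations}, J. Math. Phys. \textbf{51}, 093512 (2010).

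\bibitem{RWW} D.~Ranard, M.~Walter, and F.~Witteveen, \emph{A converse to Lieb--Robinson bounds in one dimension using index theory}, Ann. Henri Poincar\'e \textbf{23}, 3905 (2022).

\bibitem{NSY} B.~Nachtergaele, R.~Sims, and A.~Young, \emph{Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems}, Contemp. Math. \textbf{717}, 93 (2018).

\bibitem{ANW} P.~Arrighi, V.~Nesme, and R.~Werner, \emph{Unitarity plus causality implies localizability}, J. Comput. Syst. Sci. \textbf{77}, 372 (2011).

\bibitem{Tomiyama} J.~Tomiyama, \emph{On the projection of norm one in $W^*$-algebras, III}, T\^ohoku Math. J. \textbf{11}, 125 (1959).

\end{thebibliography}

\end{document}
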